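\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\ff}{\mathbb F}
\newcommand{\cL}{\mathcal L}
\newcommand{\hh}{\hat h}
\newcommand{\dgv}{\delta_{\rm GV}}
\newcommand{\Esp}{E_{\rm sp}}
\newcommand{\bv}{\mathbf v}
\newcommand{\be}{\mathbf e}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Multilevel codes beyond half the GV distance]
{Multilevel codes beyond half the Gilbert--Varshamov distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct binary multilevel concatenated codes with a decoder that may take
the last level out of turn. Construction, encoding and list decoding run in
deterministic polynomial time, and the lists have constant size. At every rate
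the decoding radius is strictly larger than both the Blokh--Zyablov bound and
half the Gilbert--Varshamov distance. On the binary symmetric channel, the
probability that the list misses the transmitted word has an exponent larger
than both the Blokh--Zyablov exponent and half the sphere-packing exponent.
\end{abstract}

\maketitle

\section{Introduction}
How many adversarial errors can a binary code of a given rate correct in
polynomial time? Most of the known answers come from concatenation \cite{for66}
and from its multilevel form, due to Blokh and Zyablov \cite{blo82}. Barg and
Z\'emor \cite{bz05} carried the multilevel construction over to expander graphs.
They reached half the Blokh--Zyablov bound $\delta_{\rm BZ}(R)$, and the
Blokh--Zyablov error exponent, in linear time. Guruswami and Rudra \cite{gr09}
showed that list decoding reaches $\delta_{\rm BZ}(R)$ itself in polynomial
time. The recent paper of Silas \cite{sil26} still names this as the best
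polynomial-time radius. It attains the list-decoding capacity for LDPC codes of
length $N$ in time $2^{O(N/\sqrt{\log N})}$.

A second benchmark is $\dgv(R)/2$, the radius of unique decoding of a code on the
Gilbert--Varshamov (GV) bound. Concatenated codes can lie on that bound
\cite{tho83}, and at very low rates they can be decoded efficiently up to half
their distance \cite{gi04,hrw20}. At rates above about $0.2$, however,
$\delta_{\rm BZ}(R)$ is smaller than $\dgv(R)/2$. There the list decoder of
\cite{gr09} corrects fewer errors than unique decoding of a random linear code.

In this paper we pass both benchmarks at every rate. Let $h$ be the binary
entropy function and put $\beta(t)=\min\{h'(t),(1-h(t))/t\}$. We list decode a
fraction $p$ of errors in polynomial time at all rates below
\begin{equation}\label{eq:main}
R^*(p)=1-h(p)-p\inf_{p<t<1/2}
\Big[\beta(t)+\int_p^t\frac{h'(v)-\beta(t)}{v}\,dv\Big].
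\end{equation}
The limit $t\to1/2$ gives the Blokh--Zyablov rate, and we show that it is never
optimal. For $p<1/4$, the choice $t=2p$ already gives more than $1-h(2p)$. Some
values follow.
\[
\begin{array}{l|ccccc}
p&0.01&0.05&0.10&0.15&0.20\\ \hline
\text{Blokh--Zyablov}&0.778&0.446&0.252&0.145&0.081\\
1-h(2p)&0.859&0.531&0.278&0.119&0.029\\
R^*(p)&0.860&0.540&0.310&0.179&0.100\\
\text{capacity }1-h(p)&0.919&0.714&0.531&0.390&0.278
\end{array}
\]

The outer codes rest on interpolation with hidden derivatives, which
Brakensiek, Chen, Putterman, Zhang and Zheng \cite{bcp26} introduced for
Reed--Solomon codes and which Jeronimo \cite{jer26} developed further. We adapt
it to curves over a fixed field and to soft inputs. The resulting decoder spends
two bits of redundancy on each bit of uncertainty left by the inner code. With a
single outer code this leads to the rate $1-h(2p)$.

The step beyond that rate comes from changing the order of decoding. We place
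many thin levels in front of one wide level. If a thin level fails, then many
inner blocks are noisy. The errors have then been spread out, and much of their
entropy is absorbed by the levels already decoded. So the wide level can be
decoded at once, ahead of its turn, after which all the remaining thin levels
succeed.

The result falls short of capacity: as $p\to0$ the redundancy is still
$(2-o(1))h(p)$. The codes are not linear, and we do not claim that their minimum
distance meets the GV bound. Unlike in \cite{bz05}, the running time is
polynomial rather than linear, and the error exponent refers to list output.

Section~\ref{sect:notation} fixes the notation. Section~\ref{sect:serial}
describes multilevel concatenation and the inner code. The outer codes and their
decoder are the subject of Section~\ref{sect:outer}. In Section~\ref{sect:turn}
we choose the parameters, give the decoding algorithm and prove the main theorem.

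\section{Notation}\label{sect:notation}
We write $\log$ for the binary logarithm and put $x_+=\max\{x,0\}$. Let
$\hh(x)=h(\min\{x,1/2\})$ and $\dgv(R)=h^{-1}(1-R)$. A Hamming ball of radius $r$
in $\{0,1\}^b$ has at most $2^{b\hh(r/b)}$ points. The binary symmetric channel
with crossover probability $p<1/2$ is denoted by BSC$(p)$. Its sphere-packing
exponent is $\Esp(R,p)=D(\dgv(R)\|p)$ for $0\le R\le1-h(p)$, where $D$ is the
binary divergence.

The following notion lets us treat the radius and the exponent together.

\begin{definition}
A \emph{profile} is a continuous function $H:[0,\infty)\to[0,1]$ with the
following property for some $t_0>0$. It equals $1$ on $[t_0,\infty)$, and on
$(0,t_0)$ it has a continuous, positive, strictly decreasing derivative.

Let an error vector consist of $n$ blocks of equal length, with relative weights
$\rho_1,\dots,\rho_n$. It is \emph{$(H,E)$-bounded} if there are
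$t_1,\dots,t_n\ge0$ such that $\sum_jt_j\le En$ and $\hh(\rho_j)\le H(t_j)$ for
all $j$.
\end{definition}

Profiles are concave and nondecreasing. We use two of them.

The first is $\hh$, with $t_0=1/2$. Every error vector of relative weight at most
$p$ is $(\hh,p)$-bounded.

The second is $H_p$, given by $H_p(D(\rho\|p))=h(\rho)$ for $p\le\rho\le1/2$,
with $t_0=D(1/2\|p)$. Its derivative is the ratio of $h'(\rho)$, which decreases,
to $\frac{d}{d\rho}D(\rho\|p)$, which increases. Note that
$1-H_p(\Esp(R,p))=R$. For every $\rho\in[0,1]$ we have
$\hh(\rho)\le H_p(D(\rho\|p))$. For blocks of length $b$, a given vector of block
weights has probability at most $2^{-b\sum_jD(\rho_j\|p)}$ on BSC$(p)$. Hence
\begin{equation}\label{eq:types}
\Pr[\text{the error is not $(H_p,E)$-bounded}]\le(b+1)^n2^{-bnE}.
\end{equation}

Running times are measured in the code length. All other parameters are fixed.

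\section{Multilevel serial concatenations}\label{sect:serial}

\subsection{Code construction}
Fix \emph{widths} $\Delta_1,\dots,\Delta_{m+1}>0$ with sum $1$, and a large
integer $b$. By Bertrand's postulate there are primes $\ell_i$ such that
$q_i=\ell_i^2$ satisfies $\Delta_ib-2\le\log q_i\le\Delta_ib$. The inner code is
an injective map
\[
A:\ \ff_{q_1}\times\dots\times\ff_{q_{m+1}}\longrightarrow\{0,1\}^b .
\]
Given outer codes $B_i\subset\ff_{q_i}^n$, the concatenated code $C$ has length
$N=bn$. It encodes $(c^1,\dots,c^{m+1})\in B_1\times\dots\times B_{m+1}$ as the
word whose $j$th block is $A(c^1_j,\dots,c^{m+1}_j)$. If $B_i$ has rate $R_i$,
then
\begin{equation}\label{eq:rate}
R(C)\ge\sum_i\Delta_iR_i-2(m+1)/b .
\end{equation}

For a set $I$ of levels put $u_I=\sum_{i\in I}\Delta_i$. Since the order of
decoding will vary, the inner code has to be good for every $I$.

\begin{lemma}\label{lem:inner}
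For all large $b$ there is a map $A$ with the following property. Fix a set $I$,
the symbols of the levels in $I$, a word $y\in\{0,1\}^b$ and a radius
$r\in\{0,\dots,b\}$. Then at most $6b\cdot2^{b(\hh(r/b)-u_I)_+}$ tuples with the
fixed symbols are mapped to within distance $r$ of $y$.
\end{lemma}

\begin{proof}
Take a uniformly random injection. There are at most $2^{b(1-u_I)}$ tuples with
the fixed symbols. Any $k$ of them all land in the ball with probability at most
$2^{kb(\hh(r/b)-1)}$. Put $\mu=2^{b(\hh(r/b)-u_I)}$ and
$k=\lceil6b\max\{1,\mu\}\rceil$. The probability that at least $k$ tuples land in
the ball is at most $(e\mu/k)^k\le2^{-6b}$. There are at most
$2^{m+1}2^{2b}(b+1)$ cases, so the union bound applies.
\end{proof}

As $b$ is constant, $A$ can be found by exhaustive search.

\subsection{The Blokh--Zyablov bound}
We recall the analysis of the standard order \cite{blo82,gr09} in our notation.
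Suppose that levels of total width $u$ are known. A block with
$\hh(\rho_j)\le u$ then has a short list of candidates, and the next outer code
must correct the other blocks. If these make up a fraction $s$ of all blocks and
the error is $(H,E)$-bounded, then $u<H(E/s)$. With many thin levels this leads
to the rate
\begin{equation}\label{eq:bz}
R_H^{\rm BZ}(E)=\int_0^1\big(1-H(E/s)\big)\,ds
=1-H(E)-E\int_E^{t_0}\frac{H'(v)}v\,dv
\end{equation}
for $0<E<t_0$. For $H=\hh$ this is the Blokh--Zyablov bound, whose inverse
function is $\delta_{\rm BZ}(R)$. For $H=H_p$ it equals
$\int_0^{1-h(p)}(1-E/\Esp(x,p))_+\,dx$. We write $E_{\rm BZ}(R,p)$ for its
inverse function. This is the Blokh--Zyablov exponent of \cite{blo82,bz05} with
the random coding exponent replaced by $\Esp$, as is appropriate for list output.
The replacement can only increase the exponent.

\section{Algebraic outer codes}\label{sect:outer}
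The outer decoder receives \emph{weights} $w_j:\ff_q\to[0,1]$, $j=1,\dots,n$,
with $\sum_aw_j(a)\le1$ for each $j$. The \emph{cost} of a word $c\in\ff_q^n$ is
\[
\frac1n\sum_{j=1}^n\min\Big\{1,\ 2\log_q\frac1{w_j(c_j)}\Big\}.
\]
The weights enter the algorithm only through the integers \eqref{eq:mult} below.
In our application they take finitely many values, so these integers can be
tabulated.

\begin{theorem}\label{thm:outer}
Let $\epsilon>0$, let $\ell$ be a sufficiently large prime in terms of
$\epsilon$, and put $q=\ell^2$. For every $\tau\ge0$ and all large $n$ one can
construct in polynomial time a linear code $B\subset\ff_q^n$ of rate at least
$1-\tau-\epsilon$ with the following property. Given any weights, all codewords
of cost at most $\tau$ can be listed in deterministic polynomial time. Their
number is bounded independently of $n$.
\end{theorem}

The proof takes up this section. If $1-\tau<\epsilon$, the zero code will do.
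Otherwise put
\[
\eta=\epsilon/12,\qquad\theta=1-\tau-3\eta\ge9\eta,\qquad
d=\lfloor\eta\ell/8\rfloor .
\]

\subsection{The curves}
We use the tower over $\ff_q$ defined by $x_{i+1}^2=(x_i^2+1)/(2x_i)$, with
$x=x_0$. By Garcia, Stichtenoth and R\"uck \cite{gsr03}, for every power $\nu$ of
$2$ it contains a function field $F$ with constant field $\ff_q$ and
$[F:\ff_q(x)]=\nu$ such that:
\begin{enumerate}
\item $F/\ff_q(x)$ is tamely ramified, and is unramified away from $\infty$ and
the roots of $\pi(x)=x^5-x$;
\item $2(\ell-1)$ finite rational places of $\ff_q(x)$ split completely in $F$.
\end{enumerate}
By the Hurwitz formula, the genus of $F$ satisfies $g\le2\nu+1$.

Choose $\nu$ so that $\kappa=n/\nu$ lies in $[\ell-1,2(\ell-1)]$, and choose $n$
of the split places $P_1,\dots,P_n$ of $F$. At $P_j$ we use the local parameter
$T=x-x(P_j)$. Let $\cL(a)$ be the Riemann--Roch space of $a$ times the pole
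divisor of $x$. Then $\dim\cL(a)\ge(a-2)\nu$, and a nonzero element of $\cL(a)$
has at most $a\nu$ zeros. For bounded $a$, bases of these spaces and their
expansions at the $P_j$ to precision $O(n)$ can be computed in polynomial time
\cite{hes02}.

Write $f^{(i)}=d^if/dx^i$. At a place of ramification index $e$, differentiation
lowers the valuation by at most $e$ if the place is finite. It raises the
valuation by at least $e$ if the place lies above $\infty$. At finite unramified
places it preserves regularity. Therefore
\begin{equation}\label{eq:der}
f\in\cL(a)\quad\Longrightarrow\quad\pi^if^{(i)}\in\cL(a+4i).
\end{equation}
Codewords will be evaluations of functions in $\cL(k)$, where
$k=\lfloor(\theta-4\eta)\kappa\rfloor$. For large $\ell$ we have
$\eta\kappa\le k<\kappa$.

\subsection{Interpolation}
The substitution \eqref{eq:subst} below is the one of \cite{bcp26}. Weights are
turned into multiplicities as in \cite{kv03}, but on a logarithmic scale.

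\begin{lemma}\label{lem:interp}
Given the weights, one can find in polynomial time a nonzero polynomial
$Q\in F[Y_0,\dots,Y_d]$ of total degree less than $\ell$, with coefficients in a
space $\cL(a)$ with $a$ bounded, that has the following property. If $f\in\cL(k)$
and $(f(P_j))_j$ has cost at most $\tau$, then $Q(f,f',\dots,f^{(d)})=0$.
\end{lemma}

\begin{proof}
Define
\begin{equation}\label{eq:mult}
\mu_j(a)=\max\big\{0,\ \lfloor d(1-\eta+\log_dw_j(a))\rfloor\big\}\le d .
\end{equation}
Let $\xi=2\log_q(1/w_j(a))=\log_\ell(1/w_j(a))$. If $\xi<1$ and $\ell$ is large,
then $\log_d(1/w_j(a))\le\xi+\eta$, so $\mu_j(a)\ge d(1-\xi-3\eta)$. Hence a word
$c$ of cost at most $\tau$ satisfies
\begin{equation}\label{eq:agree}
\sum_j\mu_j(c_j)\ge\theta dn .
\end{equation}

For $\be=(e_1,\dots,e_d)\in\mathbb Z_{\ge0}^d$ put $|\be|=\sum e_i$ and
$\omega(\be)=\sum ie_i$. Let $K=\lceil\theta d\kappa\rceil-1$. We look for $Q$ of
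the form
\[
Q=\sum_{e_0,\be}Q_{e_0,\be}\,\pi^{\omega(\be)}\,Y_0^{e_0}Y_1^{e_1}\cdots Y_d^{e_d},
\qquad Q_{e_0,\be}\in\cL\big(K-k(e_0+|\be|)-4\omega(\be)\big).
\]
Its total degree is at most $K/k\le d/\eta<\ell$. For every $j$ and $a$ we expand
the coefficients at $P_j$ and require
\begin{equation}\label{eq:subst}
Q\Big(a-\sum_{i=1}^d\frac{(-T)^i}{i!}Y_i,\ Y_1,\dots,Y_d\Big)
\equiv0\pmod{T^{\mu_j(a)}}.
\end{equation}
This is a homogeneous linear system over $\ff_q$ of size $O(n)$.

If $f(P_j)=a$, then Taylor's formula and $d<\ell$ give
\[
f\equiv a-\sum_{i=1}^d\frac{(-T)^i}{i!}f^{(i)}\pmod{T^{d+1}}.
\]
So $Q(f,\dots,f^{(d)})$ vanishes at $P_j$ to order at least $\mu_j(f(P_j))$. By
\eqref{eq:der} this function lies in $\cL(K)$. Since $K\nu<\theta dn$, inequality
\eqref{eq:agree} forces it to be zero.

It remains to show that the system has a nonzero solution. Call $\be$
\emph{light} if $k|\be|+4\omega(\be)\le(\theta-2\eta)d\kappa$. For $W\ge0$ let
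$M(W)$ be the number of $\be$ with $\omega(\be)\le W$, and let $M^*(W)$ be the
number of light ones among them.

Keep only the terms of $Q$ with $\be$ light, $\omega(\be)\le W$ and
$e_0\le\eta d$. Each such term has a coefficient space of dimension at least
$(\eta d\kappa-3)\nu\ge\eta dn/2$. So there are at least
$\frac12\eta^2d^2nM^*(W)$ unknowns. In \eqref{eq:subst}, every factor $Y_i$ that
comes from $Y_0$ is accompanied by $T^i$. Thus the coefficient of $T^r$ involves
only monomials with $\omega\le W+r$. The number of equations is therefore at most
\[
V(W)=\sum_{j,a}\ \sum_{0\le r<\mu_j(a)}M(W+r).
\]

We compare the two counts on average over $W$. Let $z=d^{-1/d}$ and
$Z=\sum_\be z^{\omega(\be)}$, and draw $\be$ with probability $z^{\omega(\be)}/Z$.
The $e_i$ are geometric random variables with
$\mathbb E\,e_i=z^i/(1-z^i)\le d/(i\ln d)$. Since $k,d\le\kappa$, for large
$\ell$ we get
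\[
\mathbb E\big[k|\be|+4\omega(\be)\big]\le kd+\frac{kd+4d^2}{\ln d}
\le(\theta-3\eta)d\kappa .
\]
By Markov's inequality, $\be$ is light with probability at least $\eta$. Hence
\[
\sum_{W\ge0}z^WM^*(W)\ge\frac{\eta Z}{1-z},\qquad
\sum_{W\ge0}z^WM(W+r)\le\frac{z^{-r}Z}{1-z}.
\]
Whenever $\mu_j(a)>0$, we have
$\sum_{r<\mu_j(a)}z^{-r}\le d\cdot d^{\mu_j(a)/d}\le d^{2-\eta}w_j(a)$. It follows
that $\sum_Wz^WV(W)\le nd^{2-\eta}Z/(1-z)$. Once $d^\eta>2/\eta^3$, some $W$ has
more unknowns than equations.
\end{proof}

\subsection{Local solutions}
In characteristic $\ell$ the differential equation may have exponentially many
solutions. The next lemma shows that at any one place, singular or not, they have
few initial segments. It uses the recursion of Roth and Ruckenstein \cite{rr00}
in several variables.

\begin{lemma}\label{lem:local}
Let $Q\in\ff_q[[T]][Y_0,\dots,Y_d]$ be nonzero and of total degree less than
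$\ell$, and let $J\ge1$. There is a set $\Lambda\subset\ff_q^J$ with
\[
|\Lambda|\le(Jq+1)^\ell\,q^{d(J/\ell+\ell)}
\]
that contains the first $J$ coefficients of every $f\in\ff_q[[T]]$ with
$Q(f,\dots,f^{(d)})=0$. If $T^v$ is the largest power of $T$ dividing $Q$, then
$\Lambda$ can be computed from $Q$ modulo $T^{v+v'}$, where $v'$ depends only on
$\ell$ and $J$.
\end{lemma}

\begin{proof}
Put $\bv_i=(1,\ i,\ i(i-1),\ \dots,\ i(i-1)\cdots(i-d+1))\in\ff_q^{d+1}$. Any
$d+1$ of these vectors with indices distinct modulo $\ell$ are linearly
independent. For $f=\sum c_iT^i$ we have
\[
(f,Tf',\dots,T^df^{(d)})=\sum_ic_iT^i\bv_i .
\]

To \emph{normalize} a nonzero polynomial over $\ff_q((T))$ is to multiply it by
the power of $T$ that makes it integral and nonzero modulo $T$. Let $Q_0(X)$ be
the normalization of $Q(X_0,X_1/T,\dots,X_d/T^d)$. Given digits $c_0,c_1,\dots$,
let $Q_{i+1}(X)$ be the normalization of $Q_i(c_i\bv_i+TX)$. Let $\bar Q_i$ be
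$Q_i$ modulo $T$, and let $\delta_i$ be its degree. Define $\Lambda$ as the set of
$(c_0,\dots,c_{J-1})$ with $\delta_J\ge1$. For the digits of a solution,
$\bar Q_J$ vanishes at $c_J\bv_J$, so $\delta_J\ge1$.

Write $Q_i(c_i\bv_i+X)=\sum_\alpha a_\alpha X^\alpha$. The normalization divides
by $T^e$, where $e=\min_\alpha(\operatorname{ord}a_\alpha+|\alpha|)$. Only terms
with $|\alpha|\le e$ survive modulo $T$. So
\[
\delta_{i+1}\le e\le\operatorname{mult}_{c_i\bv_i}\bar Q_i\le\delta_i .
\]
In particular each step loses fewer than $\ell$ digits of precision, which proves
the last assertion.

Let $G_i$ be the homogeneous part of top degree of $\bar Q_i$. If
$\delta_{i+1}=\delta_i$, then equality holds throughout the last display. This
gives
\[
\bar Q_i(X)=G_i(X-c_i\bv_i)\qquad\text{and}\qquad G_{i+1}=G_i .
\]
Suppose that two different digits at step $i$ both preserve the degree. Then
$G_i(X+c\bv_i)=G_i(X)$ for some $c\ne0$. Comparing terms of degree $\delta_i-1$
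shows that the derivative of $G_i$ in the direction $\bv_i$ is zero. Call step
$i$ \emph{free} if this derivative is zero.

Since $1\le\delta_i<\ell$, Euler's identity shows that the directions with zero
derivative form a proper subspace. A proper subspace contains $\bv_i$ for at most
$d$ residues $i$ modulo $\ell$. Hence a run of $J'$ degree-preserving steps
contains at most $d(J'/\ell+1)$ free steps.

Along an element of $\Lambda$ the degree drops fewer than $\ell$ times, so there
are at most $\ell$ runs. The element is determined by the positions and digits of
the drops, together with the sequence of digits at the free steps of the runs.
The first can be chosen in at most $(Jq+1)^\ell$ ways. The second has length at
most $d(J/\ell+\ell)$.
\end{proof}

Because $d/\ell\le\eta/8$, we can fix a constant $J$ such that the alphabet
$\Sigma=\ff_q^J$ satisfies $|\Lambda|\le|\Sigma|^{\eta/4}$ and
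$|\Sigma|^{\eta/2}\ge2$.

\subsection{An auxiliary expander code}
We remove the remaining ambiguity by passing to a subcode, an idea used for
algebraic geometry codes in \cite{gx22}. The next lemma follows Hemenway and
Wootters \cite{hw18}. We include a proof for the parameters we need.

\begin{lemma}\label{lem:pre}
Let $\ell_*=\lfloor|\Sigma|^{\eta/4}\rfloor$. For all large $n'$ one can
construct in polynomial time an $\ff_q$-linear code $B_{\rm aux}\subset\Sigma^{n'}$
of rate at least $1-3\eta$ with the following property. Given sets
$\Lambda_j\subset\Sigma$ of size at most $\ell_*$, the codewords in
$\Lambda_1\times\dots\times\Lambda_{n'}$ can be listed in polynomial time. Their
number is bounded independently of $n'$.
\end{lemma}

\begin{proof}
\emph{The local code.} Let $B_0\subset\Sigma^r$ be the kernel of a random matrix
over $\ff_q$ with $\lceil\eta Jr\rceil$ rows. Any $u$ linearly independent vectors
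all lie in $B_0$ with probability at most $|\Sigma|^{-\eta ru}$. As in
\cite{zp81}, take $u=\lceil2\ell_*/\eta\rceil$. Some product of sets of size
$\ell_*$ contains $u$ independent codewords with probability at most
\[
|\Sigma|^{\ell_*r}\,\ell_*^{ur}\,|\Sigma|^{-\eta ru}\le|\Sigma|^{-\ell_*r/2}.
\]
Some nonzero codeword has weight at most $\eta r/4$ with probability at most
$2^r|\Sigma|^{-3\eta r/4}\le|\Sigma|^{-\eta r/4}$. So for all large $r$ there is a
code $B_0$ of relative distance at least $\delta=\eta/4$ with at most $L_0=q^u$
words in each such product. Neither $\delta$ nor $L_0$ depends on $r$.

\emph{The graph.} Put $\xi=\delta^2/(8L_0^{L_0})$ and $\lambda=\xi/2$. We need an
$r$-regular bipartite multigraph with $n_1$ vertices in each part, in which any
two sets $S,S'$ from opposite parts span at most
$r|S||S'|/n_1+\lambda r\sqrt{|S||S'|}$ edges. Double covers of powers of the
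Margulis graphs provide these, for an arbitrarily large constant $r$ and every
square $n_1$ \cite{hlw06}.

Let $\mathcal K$ be a nonempty set of edges such that each of its endpoints meets
at least $\zeta r$ of them, where $\zeta\ge\xi$. Let its sets of endpoints be $S$
and $S'$, with $|S|\ge|S'|$. Then
$\zeta r|S|\le r|S||S'|/n_1+\lambda r|S|$, so $|S'|\ge\zeta n_1/2$ and
\begin{equation}\label{eq:mix}
|\mathcal K|\ge\zeta^2rn_1/2 .
\end{equation}

Let $B_{\rm aux}$ consist of the labelings of the edges by $\Sigma$ that form a
word of $B_0$ at every vertex. We take the largest square $n_1\le n'/r$ and pad
with zeros to length $n'$. For large $r$ and $n'$ the rate is at least $1-3\eta$.
By \eqref{eq:mix}, a nonzero codeword is nonzero on at least a fraction
$\delta^2/2$ of the edges.

\emph{Decoding.} At each vertex, list the words of $B_0$, at most $L_0$ in number,
that are compatible with the sets $\Lambda_j$. Each edge at the vertex partitions
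this list according to the symbol on that edge. Edges that give the same partition
form a \emph{class}. A vertex has at most $L_0^{L_0}$ classes, and the symbol on
one edge of a class determines the symbols on all its edges.

As long as some class has at least one but fewer than $\xi r$ remaining edges,
delete these edges. Each class is treated at most once. So at most
$2n_1L_0^{L_0}\xi r=\delta^2rn_1/4$ edges are deleted.

Link two remaining edges if they share a class. Each connected component
satisfies \eqref{eq:mix} with $\zeta=\xi$, so there are at most $2/\xi^2$
components. Try all choices of a symbol for one edge in each component. Each
choice determines the symbols on all remaining edges. By the distance bound they
extend to at most one codeword, which Gaussian elimination finds.
\end{proof}

\subsection{Proof of Theorem \ref{thm:outer}}
Let $n'=\lfloor(k-5)\nu/J\rfloor\le n$. Send $f\in\cL(k)$ to the first $J$
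coefficients of its expansions at $P_1,\dots,P_{n'}$. Since
$k\nu-n'J\ge5\nu\ge2g-1$, the Riemann--Roch theorem shows that this map is onto
$\Sigma^{n'}$. Fix a linear right inverse $y\mapsto f_y$, and put
\[
B=\{(f_y(P_1),\dots,f_y(P_n)):\ y\in B_{\rm aux}\}.
\]
Evaluation is injective on $\cL(k)$ because $k\nu<n$. So for large $\ell$ and $n$
the rate is at least $(1-3\eta)n'J/n\ge(1-3\eta)(1-\tau-8\eta)\ge1-\tau-\epsilon$.

To decode, compute $Q$ by Lemma~\ref{lem:interp}. Its nonzero coefficients vanish
to order $O(n)$ at any place. So Lemma~\ref{lem:local} yields sets
$\Lambda_1,\dots,\Lambda_{n'}$ at $P_1,\dots,P_{n'}$ in polynomial time. If the
codeword of $y$ has cost at most $\tau$, then $y\in\prod_j\Lambda_j$.
Lemma~\ref{lem:pre} lists all such $y$. \qed

\medskip
The factor $2$ in the cost appears because the order $d$ is limited by the ratio
$n/g$, which is of order $\sqrt q$. By the Drinfeld--Vl\u adu\c t bound
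\cite{vd83}, no other tower has a ratio of larger order.

\section{Decoding out of turn}\label{sect:turn}

\subsection{Parameters}
Fix a profile $H$ and numbers $0<E<t<t_0$. Put
\[
\beta=\min\Big\{H'(t),\frac{1-H(t)}t\Big\}>0,\qquad\sigma=\frac Et,\qquad
\Phi(v)=H(v)-\beta v .
\]
The function $\Phi$ is concave. It is nonnegative and strictly increasing on
$[0,t]$. Let
\[
U=\Phi(t)>0,\qquad\Delta=1-U=1-H(t)+\beta t ,
\]
and for $0\le u\le U$ let
\[
\tau(u)=\max\{s\in[\sigma,1]:\ \Phi(E/s)\ge u\}.
\]
Given $m$ and $\epsilon>0$, we use the construction of Section~\ref{sect:serial}
with the following components.
\begin{enumerate}
\item \emph{Thin levels} $i=1,\dots,m$, with $\Delta_i=U/m$ and
$\tau_i=\tau(u_i)$. Here $u_i=(i-1)U/m$, and we also write $u_{m+1}=U$.
\item One \emph{wide level}, with $\Delta_{m+1}=\Delta$ and
$\tau_{m+1}=2\beta E/\Delta$.
\item The inner code of Lemma~\ref{lem:inner}, with $b$ large in terms of all the
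parameters above.
\item For each level $i$, the code $B_i$ of Theorem~\ref{thm:outer} for the cost
bound $\tau_i+\epsilon$. Its rate is at least $1-\tau_i-2\epsilon$.
\end{enumerate}

\begin{proposition}\label{prop:rate}
For suitable $m,\epsilon$ and $b$, the rate of $C$ exceeds any given number less
than
\[
R_H(E,t)=1-H(E)-E\Big[\beta+\int_E^t\frac{H'(v)-\beta}v\,dv\Big].
\]
\end{proposition}

\begin{proof}
The function $\tau(u)$ is nonincreasing and takes values in $[0,1]$. Hence
$\sum_{i\le m}\Delta_i\tau_i\le\int_0^U\tau(u)\,du+1/m$. Computing this area in
the other order and integrating by parts, we get
\[
\int_0^U\tau(u)\,du=\sigma U+\int_\sigma^1\Phi(E/s)\,ds
=\Phi(E)+E\int_E^t\frac{\Phi'(v)}v\,dv .
\]
The wide level contributes $\Delta\tau_{m+1}=2\beta E$. By \eqref{eq:rate},
$R(C)\ge R_H(E,t)-1/m-2\epsilon-2(m+1)/b$.
\end{proof}

\subsection{Decoding}
Let $y_1,\dots,y_n$ be the received blocks. One \emph{stage} of the decoder starts
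with candidate codewords for a set $I$ of levels and treats a level $i\notin I$.
For each block $j$ and each $a\in\ff_{q_i}$, consider the inner words that have
the candidate symbols on $I$ and the symbol $a$ on level $i$. Let $r_j(a)$ be the
least distance from $y_j$ to such a word, and put
\[
w_j(a)=\frac{2^{-b(\hh(r_j(a)/b)-u_I)_+}}{6b(b+1)} .
\]
By Lemma~\ref{lem:inner}, the symbols $a$ with a given value of $r_j(a)$ have
total weight at most $1/(b+1)$. So these are valid weights. The stage runs the
decoder of $B_i$ on them and passes on every codeword that it finds.

For each $i^*=1,\dots,m+1$ the decoder carries out the stages in the order
\begin{equation}\label{eq:order}
1,\ \dots,\ i^*-1,\quad m+1,\quad i^*,\ \dots,\ m .
\end{equation}
It outputs all the complete tuples obtained. The running time is polynomial, and
the size of the output is bounded independently of $n$.

Fix a codeword of $C$. Let $\rho_j$ be the fraction of errors in its $j$th block,
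and put $x_j=\hh(\rho_j)$. Define
\[
\chi(u,\Delta')=\frac1n\sum_j\min\Big\{1,\frac{2(x_j-u)_+}{\Delta'}\Big\}.
\]
Suppose that the candidates on $I$ are correct. The correct symbol of level $i$
has $r_j\le\rho_jb$, and $\log q_i\ge\Delta_ib-2$. So for large $b$ the correct
word of $B_i$ has cost at most $\chi(u_I,\Delta_i)+\epsilon$. Hence the stage finds
it whenever
\begin{equation}\label{eq:stage}
\chi(u_I,\Delta_i)\le\tau_i .
\end{equation}

\begin{proposition}\label{prop:order}
If the error is $(H,E)$-bounded, then for some $i^*$ every stage of
\eqref{eq:order} satisfies \eqref{eq:stage}.
\end{proposition}

\begin{proof}
Let $s(u)$ be the fraction of blocks with $x_j>u$. Clearly
$\chi(u,\Delta')\le s(u)$ for every $\Delta'$. Suppose that $s=s(u)>0$. By
concavity of $H$, the mean of $x_j$ over these blocks is at most $H(E/s)$.
Therefore
\begin{equation}\label{eq:jensen}
u<H(E/s),\qquad
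\chi(u,\Delta)\le\frac{2s\,(H(E/s)-u)}\Delta
=\tau_{m+1}+\frac{2s\,(\Phi(E/s)-u)}\Delta .
\end{equation}
Let $i^*$ be the least $i\le m$ with $s(u_i)>\tau_i$. If there is no such $i$, let
$i^*=m+1$.

\emph{The levels before $i^*$.} For $i<i^*$ we have $u_I=u_i$ and
$\chi(u_i,\Delta_i)\le s(u_i)\le\tau_i$.

\emph{The wide level.} Here $u_I=u:=u_{i^*}$. Put $s=s(u)$. We may assume that
$s>0$. By \eqref{eq:jensen} it is enough to show that $\Phi(E/s)\le u$ or that
$s\le\tau_{m+1}$.
\begin{itemize}
\item If $i^*\le m$, then $s>\tau(u)$. So $\Phi(E/s)<u$ by the definition of
$\tau(u)$.
\item If $i^*=m+1$ and $\beta=H'(t)$, then $u=U$ is the maximum of the concave
function $\Phi$.
\item If $i^*=m+1$ and $\beta=(1-H(t))/t$, then $\Delta=2\beta t$ and
$\tau_{m+1}=\sigma$. Either $s\le\sigma$, or $E/s<t$ and $\Phi(E/s)<U=u$.
\end{itemize}

\emph{The remaining levels.} For $i^*\le i\le m$ we now have $u_I=u_i+\Delta$.
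Suppose that $s=s(u_i+\Delta)>\tau_i$. Then $s>\sigma$, so $E/s<t$. The first
inequality in \eqref{eq:jensen} gives
\[
\Phi(E/s)=H(E/s)-\beta E/s>u_i+\Delta-\beta t>u_i .
\]
This contradicts $s>\tau(u_i)$. Hence $\chi(u_I,\Delta_i)\le s\le\tau_i$.
\end{proof}

\subsection{Performance}
Put $R_H(E)=\sup_{E<t<t_0}R_H(E,t)$. For $H=\hh$ this is the function $R^*$ of
\eqref{eq:main}.

\begin{proposition}\label{prop:compare}
For every profile and every $E\in(0,t_0)$,
\[
R_H(E)>\max\{R_H^{\rm BZ}(E),\ 1-H(2E)\}.
\]
\end{proposition}

\begin{proof}
We have $\int_t^{t_0}H'(v)\,dv/v\ge(1-H(t))/t_0\ge\beta t/t_0$. So by
\eqref{eq:bz},
\[
R_H(E,t)-R_H^{\rm BZ}(E)
=E\int_t^{t_0}\frac{H'(v)}v\,dv+E\beta\Big(\ln\frac tE-1\Big)
\ge E\beta\Big(\frac t{t_0}-1+\ln\frac tE\Big).
\]
The right side is positive when $t$ is close to $t_0$.

If $2E\ge t_0$, then $1-H(2E)=0<R_H^{\rm BZ}(E)$, and we are done. Otherwise take
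$t=2E$. On $(E,2E)$ we have $H'(v)>\beta$ and $E/v<1$. Hence
\[
E\beta+\int_E^{2E}\frac Ev\,(H'(v)-\beta)\,dv
<E\beta+\int_E^{2E}(H'(v)-\beta)\,dv=H(2E)-H(E),
\]
which says that $R_H(E,2E)>1-H(2E)$.
\end{proof}

We can now state the main result. Call a family of binary codes \emph{efficient}
if it has a member for every large length $N$ divisible by some constant, if its
construction, encoder and list decoder run in deterministic polynomial time, and
if its lists have size bounded independently of $N$.

\begin{theorem}\label{thm:main}
\leavevmode
\begin{enumerate}
\item[(a)] For every $p\in(0,1/2)$ and every $R<R^*(p)$ there is an efficient
family of rate at least $R$ whose decoder lists all codewords within distance $pN$
of the received word. In particular, at every rate $R\in(0,1)$ there is an
efficient family with relative decoding radius strictly larger than
\[
\max\{\delta_{\rm BZ}(R),\ \tfrac12\dgv(R)\}.
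\]
\item[(b)] For every $p\in(0,1/2)$, $E\in(0,\Esp(0,p))$, $R<R_{H_p}(E)$ and
$\epsilon>0$ there is an efficient family of rate at least $R$ whose decoder
misses the word transmitted over {\rm BSC}$(p)$ with probability at most
$2^{-N(E-\epsilon)}$. In particular, at every rate $R\in(0,1-h(p))$ there is an
efficient family whose list error exponent is strictly larger than
\[
\max\{E_{\rm BZ}(R,p),\ \tfrac12\Esp(R,p)\}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
By Propositions~\ref{prop:rate} and \ref{prop:order}, for every $R<R_H(E)$ there
is an efficient family of rate at least $R$ whose decoder finds every codeword
with an $(H,E)$-bounded error. The inner length $b$ may be taken as large as we
wish. Taking $H=\hh$ and $E=p$ gives the first claim of (a). Taking $H=H_p$ and
using \eqref{eq:types} gives the first claim of (b), once
$\log(b+1)/b\le\epsilon$.

For the second claim in each part, let $E_1$ be the displayed maximum. Then
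$0<E_1<t_0$, and $R=R_H^{\rm BZ}(E_1)$ or $R=1-H(2E_1)$. By
Proposition~\ref{prop:compare}, $R<R_H(E_1,t)$ for some $t$. The function
$R_H(E,t)$ is continuous in $E$, so $R<R_H(E)$ for some $E>E_1$.
\end{proof}

\end{document}
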